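\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[White noise for the ILW equation]{Regularized Solutions and Invariance of White Noise for the Intermediate Long Wave Equation and its Generalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct global solutions of the periodic intermediate long wave equation with white noise initial data and prove that white noise is invariant. The solutions are almost sure limits of smooth solutions, viewed in a frame whose velocity diverges logarithmically with the cutoff. The same results hold for a class of dispersive perturbations of the Benjamin--Ono equation that need not be integrable.
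\end{abstract}
\maketitle

\section{Introduction}

The intermediate long wave (ILW) equation
\begin{equation}\label{ilw}
u_t=\partial_x\left(D\coth(\delta D)u-\delta^{-1}u-u^2\right),\qquad D=-i\partial_x,
\end{equation}
models long internal waves in a stratified fluid of depth $\delta>0$ \cite{KS}. We consider real solutions with zero mean on $\T=\R/2\pi\mathbb Z$. After the term $\delta^{-1}u_x$ is removed by a translation, \eqref{ilw} has the form
\begin{equation}\label{main}
u_t=\partial_x\left(|D|u-u^2\right)+\A u,\qquad \widehat{\A u}(k)=ia(k)\hat u(k),
\end{equation}
where
\begin{equation}\label{acond}
a\text{ is real and odd},\qquad |a(k)|\le C_a|k|^{-8}.
\end{equation}
The ILW equation has $a(k)=2k|k|/(e^{2\delta|k|}-1)$, and $a=0$ gives the Benjamin--Ono (BO) equation. We make no integrability assumption on \eqref{main}, and we have not optimized the exponent $8$.

Equation \eqref{main} is Hamiltonian and conserves the $L^2$-norm. It therefore formally preserves the law $\nu$ of white noise,
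\[
\xi(x)=\sigma\sum_{k\ne0}g_ke^{ikx},\qquad g_{-k}=\overline{g_k},
\]
where $\sigma>0$ and $g_1,g_2,\dots$ are independent complex Gaussians with $\mathbb E|g_k|^2=1$. Invariance of white noise is proved for the KdV equation in \cite{QV,Oh} on the circle and in \cite{KMV} on the line. A recent preprint \cite{NLS} treats white noise data for the cubic Schr\"odinger equation.

The BO equation is well-posed in $H^s(\T)$ for $s>-1/2$ \cite{GKT,KLV} and in a logarithmic refinement of $H^{-1/2}(\T)$ \cite{GT}, and its Gibbs measure is invariant \cite{De}. Gassot and Laurens \cite{GL} proved that the ILW equation is globally well-posed in $H^s(\T)$ for $s>-1/2$, and it is ill-posed for $s<-1/2$ \cite{CFLOP}. Invariant measures for the ILW equation that are associated with the energy and the higher conservation laws are studied in \cite{LOZ,CLO}. White noise belongs to $H^s(\T)$ only for $s<-1/2$, and to our knowledge no ILW dynamics has been constructed for it.

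There is an obstruction to doing so: short waves make long waves drift, and for white noise the drift velocity is infinite. Tzvetkov \cite{Tz} identified this divergence for the BO equation written in Birkhoff coordinates, renormalized the flow in those coordinates, and asked for a corresponding result for the PDE. We treat it by the method that Hunter and Shu \cite{HS} used to give a meaning to the contour dynamics of SQG fronts. They introduce a cutoff, make a Galilean transformation whose velocity diverges with the cutoff, and then remove the cutoff. Their cutoff is at long distances. Ours is at a large wavenumber $N$, and the velocity is $2c_N$, where
\begin{equation}\label{cN}
c_N=\sigma^2\sum_{j=1}^N\frac1j .
\end{equation}

Let $u_N$ be the smooth solution of \eqref{main} whose initial data consist of the modes $|k|\le N$ of $\xi$. In Theorem~\ref{thm}, we prove that $u_N(x+2c_Nt,t)$ converges almost surely in $C([-T,T];H^s(\T))$ for all $T>0$ and $s<-1/2$. The limit defines a flow that preserves white noise, and convergence fails in the original frame. Theorem~\ref{thmilw} states the result for the ILW equation, together with its deep-water limit. Our solutions are defined as limits; we do not prove that they are unique in some larger class of weak solutions.

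The case $a=0$ is included, but there the smooth solutions are given by G\'erard's explicit formula \cite{Ge}. Our concern is the case $a\ne0$, in which that formula fails and the BO Lax operator is not isospectral. We regard $\A u$ as a forcing term, as in \cite{CFLOP,GL}, and replace the formula by a closed system of ODEs for two operators. Two features of this system drive the proof. First, the forcing averages out at high wavenumbers. Second, the divergent constants in the stability estimates multiply a double time integral, so they cost only a factor $\exp(C(\log N)^{3/4})$, which is smaller than every power of $N$.

We borrow several other ideas. The Lax pairs for spectral Hamiltonians are versions of those in \cite{GK,KLV}, and commuting flows were used to study white noise in \cite{KMV}. Truncated flows with a small defect were used to prove invariance in \cite{TV}. The conjugation in the Appendix is a unitary form of Tao's gauge transformation \cite{Tao}.

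The paper is arranged as follows. Section~\ref{sec:dim} explains the divergence by scaling. In Section~\ref{sec:reg}, we derive the operator equations, and in Section~\ref{sec:approx}, we introduce an approximate equation that preserves white noise exactly. In Section~\ref{sec:gwp}, we compare the two and prove the theorems. The Appendix contains the estimates for the random Lax operator.

\section{Dimensional analysis}\label{sec:dim}

This section is motivation and is not used in the proofs.

At small scales, \eqref{main} reduces to the BO equation, which is invariant under $u\mapsto\lambda u(\lambda x,\lambda^2t)$. The critical Sobolev exponent is $-1/2$. The part of $\xi$ with wavenumbers of order $\mu$ has amplitude of order $\mu^{1/2}$, so the ratio of the nonlinear and dispersive terms at that scale is $\mu^{-1/2}$. Thus, although it is rough, white noise is weakly nonlinear at small scales.

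Its cumulative effect is not small. The frequency of the $k$th BO mode is $k^2-2\sum_j\min(k,j)I_j$, where the actions satisfy $I_j\approx|\hat u(j)|^2/j$ at small amplitude \cite{GK}. For cut-off white noise, the divergent part of this frequency is $-2kc_N$. It is linear in $k$, so a Galilean transformation removes it. The same anomalous scaling, in which a dilation must be accompanied by a logarithmic change of frame, occurs for SQG fronts \cite{HS}.

\section{Regularized equations}\label{sec:reg}

In this section, we write the cut-off problem in the moving frame and convert it into a system of operator equations.

\subsection{Notation}

We let $\ip fh=\frac1{2\pi}\int_\T f\bar h\,dx$, with norm $\|\cdot\|$, and write $\|\cdot\|_s$ for the $H^s$-norm. The projection onto modes $|k|\le\mu$ is $P_\mu$, and $P_{>\mu}=I-P_\mu$. The projection onto the space $L^2_+$ of functions with modes $k\ge0$ is $\Pi$. On $L^2_+$ we define $T_bh=\Pi(bh)$ and $Sh=e^{ix}h$. For a real, zero-mean function $F$, we write
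\[
F_k=\hat F(k),\qquad \|F\|_*=\sum_{k\ge1}k^3|F_k|.
\]
We fix a real function $\chi\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$. We give the estimates for $0\le t\le T$; negative times are treated in the same way. The constants in $\lesssim$ depend only on $\sigma$, $T$, $C_a$, $s$, and fixed cutoff functions.

Following \cite{EKY}, we write $X\prec Y$, or $X=O_\prec(Y)$, if
\[
\mathbb P(|X|>N^\epsilon Y)\le C_{\epsilon,r}N^{-r}\qquad\text{for all }\epsilon,r>0.
\]
If there are parameters, the supremum of $|X|/Y$ over them is meant. Events of probability $O(N^{-r})$ for every $r$ are discarded without comment. By hypercontractivity, a polynomial $X$ of degree at most two in Gaussian variables satisfies $X-\mathbb EX\prec(\operatorname{Var}X)^{1/2}$. Such bounds hold uniformly over $N^C$ parameter values. They also hold uniformly in $t\in[0,T]$ if the Lipschitz constant in $t$ is $O_\prec(N^C)$.

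For $f\in C_c^\infty(\R)$, we write $f(\lambda)=\int\hat f(\tau)e^{i\tau\lambda}d\tau$ and $[f]=\int|\tau\hat f(\tau)|\,d\tau$, so that $[f(\cdot/\mu)]=[f]/\mu$. If $H$ and $K$ are self-adjoint and $K$ is bounded, then Duhamel's formula gives
\begin{equation}\label{oplip}
\|f(H+K)-f(H)\|\le[f]\,\|K\|,\qquad \|[f(H),X]\|\le[f]\,\|[H,X]\|.
\end{equation}
The second inequality holds on any space on which $e^{i\tau H}$ is unitary.

\subsection{Cutoff regularization}

Let $u_N$ solve \eqref{main} with $u_N(0)=P_N\xi$, and let
\[
\tilde u_N(x,t)=u_N(x+2c_Nt,t).
\]
By Galilean invariance, $q=\tilde u_N-c_N$ solves \eqref{main} with initial data $P_N\xi-c_N$. Thus, the change of frame amounts to subtracting a divergent constant from the data.

\subsection{The Lax operator}

For a smooth real function $q$, let $L=L_q=D-T_q$ on $L^2_+$. Then $L1=-\Pi q$. Since $\Pi(e^{ix}f)=S\Pi f+\hat f(-1)$, we have
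\begin{equation}\label{LS}
LSh=S(L+1)h+\ip{Sh}{L1}1,\qquad S^*LS=L+1.
\end{equation}
By the min--max principle, the eigenvalues of $L$ satisfy $\lambda_{n+1}\ge\lambda_n+1$ \cite{GK}. We denote the normalized eigenfunctions by $f_n$.

We say that $\kappa\ge2$ is \emph{admissible} for $q$ if $L\ge-\kappa/2$ and $|\hat q(0)|\le\kappa$. In that case, we set $\|h\|_\E^2=\ip{(L+\kappa)h}h$ and use the same symbol for the operator norm. We have
\begin{equation}\label{basic}
\|h\|^2\le\frac2\kappa\|h\|_\E^2,\qquad \|1\|_\E^2\le2\kappa,\qquad |\ip{Lf}h|\le\|f\|_\E\|h\|_\E .
\end{equation}

\begin{lemma}\label{shift}
If $\kappa$ is admissible, then for $k,\mu\ge1$
\[
\|S^k\|_\E\lesssim k^{1/2},\quad \|S^{*k}\|_\E\lesssim k,\quad \|[L,S^k]\|_\E\lesssim k^2\kappa,\quad
|\hat q(k)|\lesssim k^{1/2}\kappa,\quad \|P_\mu q\|\lesssim\kappa\mu^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{LS}, $\|S^kh\|_\E^2=\|h\|_\E^2+k\|h\|^2$, which gives the first bound. It also gives
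\[
\|S^{*k}h\|_\E\le\|S^kS^{*k}h\|_\E\le\|h\|_\E+\sum_{j<k}|\hat h(j)|\,\|S^j1\|_\E\lesssim k\|h\|_\E .
\]
Equations \eqref{LS}--\eqref{basic} show that $\|[L,S]\|_\E\lesssim\kappa$, and the third bound follows by telescoping. The fourth follows from $\hat q(k)=-\ip{L1}{S^k1}$.

Finally, let $X=\|P_\mu\Pi q\|$ and $h=X^{-1}P_\mu\Pi q$. Then
\[
X^2=|\ip{L1}h|^2\le2\kappa\|h\|_\E^2\le2\kappa\left(\mu+\kappa+\|P_\mu q\|_{L^\infty}\right)\lesssim\kappa\left(\mu+\kappa+\mu^{1/2}X\right),
\]
so $X\lesssim\kappa\mu^{1/2}$.
\end{proof}

For $k\ge1$, we approximate $\hat q(k)=-\ip{S^{*k}L1}1$ by
\[
X_k^\mu(q)=-\ip{S^{*k}\chi_\mu(L)1}1,\qquad \chi_\mu(\lambda)=\lambda\chi(\lambda/\mu),
\]
which converges to $\hat q(k)$ as $\mu\to\infty$. Let $\phi_1(x)=x[\chi(x)-\chi(2x)]$ for $x>0$, extended by zero. Let $\phi_2\in C_c^\infty(0,\infty)$ be real and equal to $1$ on the support of $\phi_1$.

\begin{lemma}\label{block}
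If $\kappa$ is admissible and $\mu\ge\kappa$, then
\[
X_k^\mu-X_k^{\mu/2}=-\mu\ip{S^{*k}\phi_1(L/\mu)1}{\phi_2(L/\mu)1}+O(k^2\kappa^2/\mu),
\]
and $\|\phi_j(L/\mu)1\|\lesssim\min\{(\kappa/\mu)^{1/2},\|q\|/\mu\}$.
\end{lemma}

\begin{proof}
The left-hand side is $-\mu\ip{\phi_1(L/\mu)1}{S^k1}$. Since $\phi_1(1-\phi_2)=0$, the error is
\[
-\mu\ip{\phi_1(L/\mu)1}{[\phi_2(L/\mu),S^k]1}.
\]
Its size is at most $C\|1\|_\E^2\|[\phi_2(L/\mu),S^k]\|_\E\lesssim k^2\kappa^2/\mu$, by \eqref{oplip} and Lemma~\ref{shift}. The last statement follows from the spectral theorem, \eqref{basic}, and $\|L1\|\le\|q\|$.
\end{proof}

\subsection{Forced equations}

We consider equations
\begin{equation}\label{forced}
q_t=\mathcal V_\psi(q)+F,
\end{equation}
where $F$ is real, smooth in $x$, continuous in $t$, and has zero mean. There are two cases:
\begin{itemize}
\item[(a)] $\psi(\lambda)=2\lambda+1$ and $\mathcal V_\psi(q)=\partial_x(|D|q-q^2)$;
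\item[(b)] $\psi\in C_c^\infty(\R)$ is real and $\mathcal V_\psi(q)=\partial_x\rho_\psi(q)$, where $\rho_\psi(q)=\sum_n\psi(\lambda_n)|f_n|^2$.
\end{itemize}

\begin{proposition}\label{frame}
Let $q$ be a smooth solution of \eqref{forced}, and let $L_0=L_{q(0)}$. There are unitary operators $W(t)$, with $W(0)=I$ and $W(t)1=1$, such that $\bL=W^*L_qW$ and $Z=W^*S^*W$ satisfy
\begin{align}
\bL&=L_0+K,& K(t)&=-\int_0^tW^*T_FW\,ds=-\int_0^t\sum_{k\ge1}\left(\overline{F_k}Z^k+F_kZ^{*k}\right)ds,\label{Keq}\\
Z&=YS^*,& Y_t&=i\psi(\bL)Y,\qquad Y(0)=I.\label{Yeq}
\end{align}
In particular, $\hat q(k)=-\ip{Z^k\bL1}1$ and $X_k^\mu(q)=-\ip{Z^k\chi_\mu(\bL)1}1$.
\end{proposition}

\begin{proof}
We first find a skew-adjoint operator $\mathcal P$, depending on $q$, such that
\begin{equation}\label{Pid}
[\mathcal P,L]=-T_{\mathcal V_\psi(q)},\qquad [S^*,\mathcal P]=i\psi(L)S^*,\qquad \mathcal P1=0.
\end{equation}
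In case (a), the operator $\mathcal B=i(T_{|D|q}-T_q^2)$ satisfies
\[
[\mathcal B,L]=-T_{\mathcal V_\psi(q)},\qquad [S^*,\mathcal B]=i\left((L+1)^2S^*-S^*L^2\right),\qquad \mathcal B1=-iL^21,
\]
by \cite[Theorem 2 and Section 2]{Ge}. We take $\mathcal P=\mathcal B+iL^2$.

In case (b), suppose that $Lf=\lambda f$, and let $r=(I-\Pi)(qf)=qf-Df+\lambda f$. Then $LT_f=T_f(D+\lambda)-T_r$. This identity and its adjoint give
\[
[L,T_fT_{\bar f}]=T_fT_{\bar r}-T_rT_{\bar f}=T_{f\bar r-r\bar f}=-iT_{\partial_x|f|^2}.
\]
Moreover, $[S^*,T_fT_{\bar f}]h=\ip hfS^*f$ and $T_fT_{\bar f}1=\ip1ff$. Hence \eqref{Pid} holds with
\[
\mathcal P=i\sum_n\psi(\lambda_n)T_{f_n}T_{\bar f_n}-i\psi(L).
\]

Let $W_t=\mathcal PW$ with $W(0)=I$. In case (b), $\mathcal P$ is bounded on each $H^m\cap L^2_+$. In case (a), it is strongly $C^1$ in $t$ on the fixed domain $H^2\cap L^2_+$, so Kato's theorem gives a unitary propagator that preserves this domain \cite[Section X.12]{RS}. Differentiating $\ip{L_qWf}{Wh}$ and $\ip{S^*Wf}{Wh}$ for $f,h$ in the domain, we obtain $\bL_t=-W^*T_FW$ and $Z_t=i\psi(\bL)Z$, which prove the result.
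\end{proof}

In case (a) with $F=0$, this is the formula of \cite{Ge}. The proposition also shows that smooth solutions in case (a) are global, both when $F$ is prescribed and when $F=\A q$. Indeed, the usual energy method continues a smooth solution for as long as its $H^2$-norm is bounded, and
\[
\frac d{dt}\|L^{m+1}1\|\le\sum_{j=0}^m\|L^jT_FL^{m-j}1\|.
\]
Since $L^{m+1}1=-L^m\Pi q$, the cases $m=0,1,2$ bound the $L^2$, $H^1$, and $H^2$-norms of $q$ in turn.

We will use the following form of Gr\"onwall's inequality. For bounded $y\ge0$ and $\kappa\ge1$,
\begin{equation}\label{gron}
y(t)\lesssim\epsilon+\int_0^ty+\kappa\int_0^t\!\!\int_0^sy\quad\text{on }[0,T]\qquad\Longrightarrow\qquad y\lesssim\epsilon\,e^{C\sqrt\kappa}.
\end{equation}
To see this, note that $G=\int y+\sqrt\kappa\iint y$ satisfies $G'\lesssim\epsilon+\sqrt\kappa\,G$.

\begin{lemma}\label{stab}
Let $q$ solve \eqref{forced} in case (a). Suppose that $\kappa\ge2$ and
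\begin{equation}\label{hyp}
L_0\ge-\kappa/4,\qquad |\hat q(0)|\le\kappa,\qquad \int_0^T\|F\|_{L^\infty}dt\le\kappa/4,\qquad \|F\|_*\lesssim\kappa .
\end{equation}
Then $\kappa$ is admissible for every $q(t)$. The $\E$-norms defined by $L_0$ and $\bL(t)$ are uniformly equivalent, and
\begin{equation}\label{Ebds}
\|Y\|_\E+\|Y^*\|_\E\lesssim1,\qquad \|Z^k\|_\E+\|Z^{*k}\|_\E\lesssim k.
\end{equation}
Suppose that $\tilde q$ is a second such solution with the same initial data, and that $F=\A q$ and $\tilde F=\A\tilde q+e$. Then
\[
|\hat q(k,t)-\hat{\tilde q}(k,t)|\lesssim k^3\kappa e^{C\sqrt\kappa}\int_0^T\|e\|_*\,dt .
\]
\end{lemma}

\begin{proof}
The first two claims follow from $\|K\|\le\kappa/4$. The bound for $Y$ and $Y^*$ follows from
\[
\frac d{dt}\ip{(\bL+\kappa)Yh}{Yh}=\ip{K_tYh}{Yh}.
\]
The bound for $Z$ is Lemma~\ref{shift} applied to $q(t)$.

Let $y=\|K-\tilde K\|_\E$. Duhamel's formula and the identity $Y^*-\tilde Y^*=-Y^*(Y-\tilde Y)\tilde Y^*$ bound both $\|Y-\tilde Y\|_\E$ and $\|Y^*-\tilde Y^*\|_\E$ by $C\int_0^ty$. Hence
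\[
\|Z^k-\tilde Z^k\|_\E+\|Z^{*k}-\tilde Z^{*k}\|_\E\lesssim k^3\int_0^ty .
\]
From $\hat q(k)=-\ip{\bL1}{Z^{*k}1}$, \eqref{basic}, and \eqref{Keq}, we get
\[
|\hat q(k)-\hat{\tilde q}(k)|\lesssim y+k^3\kappa\int_0^ty,\qquad
y(t)\lesssim\int_0^t\|F-\tilde F\|_*+\kappa\int_0^t\!\!\int_0^sy .
\]
By \eqref{acond}, the first inequality gives $\|F-\tilde F\|_*\lesssim\|e\|_*+y+\kappa\int_0^ty$. The result now follows from \eqref{gron}.
\end{proof}

\section{Approximate equation}\label{sec:approx}

In this section, we introduce a finite-dimensional equation that preserves white noise and almost has the form \eqref{forced}. We fix the scales and the symbol
\[
M=N^{1/100},\qquad M_0=M^{1/4},\qquad M_1=M^{1/8},\qquad \psi(\lambda)=(2\lambda+1)\chi(\lambda/M).
\]
The approximate equation, for real zero-mean $v=P_Nv$, is
\begin{equation}\label{approx}
v_t=P_N\partial_x\rho_\psi(v-c_N)+\A v,\qquad v(0)=P_N\xi .
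\end{equation}

\subsection{Hamiltonian structure}

The eigenvalues $\lambda_n$ of $L_{v-c_N}$ are simple, so
\[
\mathcal H(v)=\sum_n\int_{\lambda_n}^\infty\psi(\lambda)\,d\lambda
\]
is a locally finite sum of smooth functions. Its derivative in the direction $h$ is $\ip h{\rho_\psi}$. The first term in \eqref{approx} is therefore Hamiltonian and preserves Lebesgue measure. Since $\mathcal H$ is invariant under translations, this term also conserves $\|v\|$. The second term generates a rotation of each Fourier mode. It follows that \eqref{approx} has a global flow, and that $v(t)$ has the same law as $P_N\xi$ for every $t$.

At most $4M+1$ eigenvalues lie in the support of $\psi$, so $\|v_t\|\prec N^C$. Estimates for $P_N\xi$ therefore extend to $v(t)$, uniformly in $t$. In particular, with $\Theta$ defined in \eqref{Theta},
\begin{equation}\label{vbds}
\max_k|\hat v(k,t)|\le\log N,\qquad \|v(t)\|_{L^\infty}\prec N^{1/2},\qquad \Theta(v(t))\prec1.
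\end{equation}
By Lemma~\ref{form}, $v(t)-c_N$ has an admissible constant that is $O_\prec(1)$.

\subsection{Truncation error}

The function $q_2=v-c_N$ solves \eqref{forced} in case (b) with forcing $F+G$, where
\[
F=\A v,\qquad G=-P_{>N}\partial_x\rho_\psi(q_2).
\]

\begin{lemma}\label{defect}
We have $\|G\|_{-3/8}\prec M^3N^{-1/8}$, uniformly in $t$.
\end{lemma}

\begin{proof}
Let $f$ be a normalized eigenfunction with eigenvalue $|\lambda|\le2M$. Lemma~\ref{form} gives $\|f\|_{1/2}\lesssim M^{1/2}$. Let $n_0=N^{1/2}$. Only the modes of $v$ in $(N-n_0,N]$ contribute to $P_{>N}T_vP_{n_0}f$. The equation $(D+c_N-\lambda)f=T_vf$ therefore gives
\[
\|P_{>N}f\|_1\lesssim\|P_{>N-n_0}v\|\,\|P_{n_0}f\|_{L^\infty}+\|v\|_{L^\infty}\|P_{>n_0}f\|\prec M^{1/2}N^{1/4}.
\]
Hence $\|P_{>N}f\|_{5/8}\prec M^{1/2}N^{-1/8}$ and $\|\hat f\|_{\ell^1}\prec M^{1/2}$. For $j>N$, the $j$th Fourier coefficient of $|f|^2$ is $\sum_{m\ge0}\hat f(j+m)\overline{\hat f(m)}$. Young's inequality then gives $\|P_{>N}|f|^2\|_{5/8}\prec MN^{-1/8}$. The sum defining $\rho_\psi$ has $O(M)$ terms, with coefficients $O(M)$.
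\end{proof}

We denote the operators in Proposition~\ref{frame} for $q_2$ by a subscript $2$, and we write
\[
\bL_2=\bL_2(0)+K_2+K_G,
\]
where $K_2$ and $K_G$ are the contributions of $F$ and $G$ to \eqref{Keq}.

Let $f=\psi$, or $f=\chi_\mu$ with $1\le\mu\le M$. Then $[f]\lesssim1$. Moreover, $f(\lambda)=h(1/(\lambda+4M))$, where $[h]\lesssim\|h'\|_{L^2}^{1/2}\|h''\|_{L^2}^{1/2}\lesssim M^2$. Thus, for self-adjoint $H,H'\ge-M$,
\begin{equation}\label{reslip}
\|f(H)-f(H')\|\lesssim M^2\|(H+4M)^{-1}-(H'+4M)^{-1}\|.
\end{equation}

\begin{lemma}\label{ref}
For these functions $f$, and for $\mu\in\{M_0,M_1\}$, we have, uniformly in $t$ and $k\ge1$,
\begin{gather}
\|f(\bL_2)-f(\bL_2(0)+K_2)\|\prec M^{-1},\label{ref1}\\
|\partial_tX_k^\mu(q_2)|\prec k^3\mu,\qquad |\hat v(k)-X_k^\mu(q_2)|\prec k^2\mu^{-3/8}.\label{ref2}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{form}, the form $Q_t(h)=\ip{(\bL_2(t)+4M)h}h$ is comparable to $\|(D+M)^{1/2}W_2(t)h\|^2$. The product of two $H^{1/2}$-functions belongs to $H^{3/8}$, so Lemma~\ref{defect} gives
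\[
|\ip{\partial_tK_Gh}h|\prec M^3N^{-1/8}Q_t(h).
\]
Also $\|\partial_tK_2\|\prec1$. Hence $|\partial_tQ_t|\le Q_t$, and the forms $Q_t$ are uniformly comparable.

It follows that subtracting $K_G(t)-K_G(t')$ from $\bL_2(t)$ changes its resolvent at $-4M$ by $O_\prec(M^2N^{-1/8}|t-t'|)$. By \eqref{reslip}, it changes $f(\bL_2(t))$ by $O_\prec(M^{-1}|t-t'|)$. Taking $t'=0$ proves \eqref{ref1}. Using \eqref{oplip} for $K_2$, we also see that $f(\bL_2(t))$ is Lipschitz in $t$ with constant $O_\prec(1)$.

The other terms in $\partial_tX_k^\mu$ are
\[
-i\sum_{j<k}\ip{\psi(\bL_2)Z_2^{k-j}\chi_\mu(\bL_2)1}{Z_2^{*j}1}.
\]
We estimate them in the $\E$-norm of $q_2(t)$. On the spectrum, $|\psi(\lambda)|\lesssim\lambda+\kappa$, and $\|\chi_\mu(\bL_2)1\|_\E\prec\mu$. Lemma~\ref{shift} then gives the first bound in \eqref{ref2}.

For the second bound, we fix $t$ and replace $v(t)$ by $P_N\xi$, which has the same law. We sum Lemma~\ref{block} over the scales $\mu'=2\mu,4\mu,\dots$. For $\mu'\le N^2$, Proposition~\ref{cancel} at time zero bounds each term by $O_\prec(k^2\mu'^{-3/8})$. For $\mu'>N^2$, each term is $O_\prec(k^2N/\mu')$, since $\|q_2\|\prec N^{1/2}$. The bound is trivial for $k>N$, and it is uniform in $t$ by the Lipschitz estimates above.
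\end{proof}

\section{Global solutions and invariance of white noise}\label{sec:gwp}

In this section, we prove the main result for \eqref{main} and then apply it to the ILW equation.

\begin{theorem}\label{thm}
Suppose that $a$ satisfies \eqref{acond}, $\sigma>0$, and $s<-1/2$. Let $u_N$ solve \eqref{main} with $u_N(0)=P_N\xi$, and let $\tilde u_N(x,t)=u_N(x+2c_Nt,t)$, where $c_N$ is given by \eqref{cN}.
\begin{itemize}
\item[(i)] Almost surely, $\tilde u_N$ converges in $C([-T,T];H^s(\T))$ for every $T>0$ to a limit $u$ with $u(0)=\xi$.
\item[(ii)] The maps $\Phi_t\colon\xi\mapsto u(t)$ preserve $\nu$. For all $t,t'\in\R$, we have $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere with respect to $\nu$.
\item[(iii)] Almost surely, $u_N\to0$ as a distribution on $\T\times\R$, and no subsequence of $u_N$ converges in $C([0,T];H^s(\T))$.
\item[(iv)] If $a_n\to a$ pointwise and \eqref{acond} holds uniformly, then the corresponding limits converge to $u$ in probability in $C([-T,T];H^s(\T))$.
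\end{itemize}
\end{theorem}

\subsection{Comparison with the approximate equation}

Let $N$ be dyadic and $N\le N'\le2N$. Let $\mathcal G_N$ be the event that $\Theta(P_{2N}\xi)\le(\log N)^{9/16}$. Every moment norm of $\Theta(P_{2N}\xi)^2$ is $O(\log N)$, so
\begin{equation}\label{summ}
\sum_{N\text{ dyadic}}\mathbb P(\mathcal G_N^c)<\infty .
\end{equation}
The projections $P_{N'}$ are uniformly bounded on $L^8$. By Lemma~\ref{form}, it follows that on $\mathcal G_N$
\begin{equation}\label{lower}
L_{P_{N'}\xi-c_{N'}}\ge-C(\log N)^{3/2}\qquad\text{for all }N'\le2N.
\end{equation}

\begin{proposition}\label{compare}
Let $\gamma=1/4000$, and let $v$ solve \eqref{approx}. On $\mathcal G_N$ we have, uniformly in $N'$, $t$, and $k,\mu\ge1$,
\[
|\hat{\tilde u}_{N'}(k,t)-\hat v(k,t)|\prec k^3N^{-\gamma},\qquad \|P_\mu\tilde u_{N'}(t)\|\prec\mu^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $q=\tilde u_{N'}-c_{N'}$. We compare $q$ with $q_2=v-c_N$ through the solution $q_1$ of \eqref{forced}, case (a), with
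\[
q_1(0)=q(0),\qquad F=\A v .
\]
We denote its operators by a subscript $1$.

\emph{Step 1: A priori bounds.} By \eqref{vbds}, $\|\A v\|_*\lesssim\log N$. By \eqref{lower} and \eqref{Keq}, the constant
\[
\kappa(t)=C(\log N)^{3/2}+2\int_0^t\|\A q\|_{L^\infty}ds
\]
is admissible for $q(t)$. Lemma~\ref{shift} gives $\|\A q\|_*\lesssim\kappa(t)$, so $\kappa(t)\lesssim(\log N)^{3/2}$ by Gr\"onwall's inequality. Thus, both $q$ and $q_1$ satisfy \eqref{hyp} with $\kappa=C'(\log N)^{3/2}$. In particular,
\[
e^{C\sqrt\kappa}\prec1,
\]
and the bound for $P_\mu\tilde u_{N'}$ follows from Lemma~\ref{shift}. Below, $\E$ refers to $L_0=L_{q_1(0)}$ and this value of $\kappa$.

\emph{Step 2: Low wavenumbers.} Let $\tn X$ denote the norm of $X\colon\E\to L^2$, and let $\eta=\tn{Y_1-Y_2}$. We telescope, placing the contractions $Z_2$ on the left and the operators $Z_1$ on the right, and use $Y_1^*-Y_2^*=-Y_2^*(Y_1-Y_2)Y_1^*$. Then \eqref{Ebds} and \eqref{Keq} give
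\begin{equation}\label{ZK}
\tn{Z_1^k-Z_2^k}+\tn{Z_1^{*k}-Z_2^{*k}}\lesssim k^2\eta,\qquad \tn{K_1-K_2}\lesssim\kappa\int_0^t\eta .
\end{equation}

Let $f=\psi$ or $f=\chi_{M_0}$. We claim that
\begin{equation}\label{fdiff}
\tn{f(\bL_1)-f(\bL_2)}\lesssim\tn{K_1-K_2}+O_\prec(M^{-1}).
\end{equation}
To prove this, we pass from $\bL_1=L_0+K_1$ to $L_0+K_2$, then to $\bL_2(0)+K_2$, and then to $\bL_2$. The first difference is bounded by $C[f]\,\tn{K_1-K_2}$. This follows from Duhamel's formula with $e^{i\tau\bL_1}$, which is uniformly bounded on $\E$, placed on the right. For the second difference, let $R_1$ and $R_2$ be the resolvents of $L_0$ and $\bL_2(0)$ at $-4M$. After $K_2$ is added, the difference of the resolvents is
\[
(I+R_1K_2)^{-1}(R_1-R_2)(I+K_2R_2)^{-1}.
\]
By Lemma~\ref{resolvent} and \eqref{reslip}, the second difference is $O_\prec(M^2N^{-3/16})$. The third is estimated in \eqref{ref1}. This proves \eqref{fdiff}.

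Let $J(t)=\chi(2\bL_1(t)/M)$. Then
\[
(2\bL_1+1)J=\psi(\bL_1)J,\qquad \tn{I-J}\lesssim M^{-1/2},\qquad \|J_t\|\lesssim\kappa/M,
\]
and
\[
\frac d{dt}\left(Y_2^*JY_1\right)=Y_2^*\left(i[\psi(\bL_1)-\psi(\bL_2)]J+J_t\right)Y_1 .
\]
Integrating, and using \eqref{ZK}--\eqref{fdiff}, we get
\[
\eta(t)\lesssim O_\prec(M^{-1/2})+\kappa\int_0^t\!\!\int_0^s\eta .
\]
Hence $\eta\prec M^{-1/2}$ by \eqref{gron}. Since $\|\chi_{M_0}(\bL_1)1\|_\E\prec M_0$, it follows from \eqref{ZK}--\eqref{fdiff} that
\begin{equation}\label{low}
|X_k^{M_0}(q_1)-X_k^{M_0}(q_2)|\prec k^2M_0M^{-1/2}=k^2M^{-1/4}.
\end{equation}

\emph{Step 3: Averaging of the forcing.} In this step and the next, we omit the subscript $1$ on operators. We take $M_0\le\mu\le N^2$ and write $\phi^\mu=\phi(L_0/\mu)$ for real $\phi\in C_c^\infty(0,\infty)$.

By \eqref{oplip}, $\|\phi(\bL/\mu)-\phi^\mu\|\prec\mu^{-1}$, and the time derivative of $Y^*\phi(\bL/\mu)Y$ is $O_\prec(\mu^{-1})$. Hence $\|[Y,\phi^\mu]\|\prec\mu^{-1}$. Lemma~\ref{cutoff} gives $\|[S^*,\phi^\mu]\|\prec\mu^{-3/8}$, so
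\begin{equation}\label{Zcomm}
\|[Z,\phi^\mu]\|\prec\mu^{-3/8}.
\end{equation}

Choose a real $\zeta\in C_c^\infty(0,\infty)$ that equals $1$ on the support of $\phi$, and let $\Omega=(\zeta^\mu Z)^k$. Equation \eqref{Yeq} gives
\[
(\zeta^\mu Z)_t=2i\mu\,(x\zeta)^\mu Z+O_\prec(1).
\]
We differentiate $\Omega$ and move all the cutoffs to the right by \eqref{Zcomm}. This gives
\begin{equation}\label{osc}
Z^k\phi^\mu=\frac1{2ik\mu}\,\Omega_t\,(\phi/x)^\mu+O_\prec(k^2\mu^{-3/8}).
\end{equation}

Next, let $F_k^\flat=ia(k)X_k^{M_1}(q_2)$. By \eqref{ref2},
\[
|F_k-F_k^\flat|\prec|a(k)|k^2M_1^{-3/8},\qquad |F_k^\flat|+|\partial_tF_k^\flat|\prec|a(k)|k^3M_1 .
\]
In $\int_0^t\overline{F_k}Z^k\phi^\mu ds$, we replace $F_k$ by $F_k^\flat$, use \eqref{osc}, and integrate by parts. The terms with $Z^{*k}$ are reduced to these by taking adjoints and using \eqref{Zcomm}. After summing over $k$, we obtain
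\begin{equation}\label{Ksmall}
\|K(t)\phi^\mu\|\prec M_1^{-3/8}+\frac{M_1}\mu+\mu^{-3/8}\lesssim M_1^{-3/8}.
\end{equation}

\emph{Step 4: High wavenumbers.} Let $Y_0=e^{it(2L_0+1)}$ and $U=Y_0S^*$. Since $Y_0$ commutes with $\phi^\mu$, Duhamel's formula and \eqref{Ksmall} give $\|(Y-Y_0)\phi^\mu\|\prec M_1^{-3/8}$ for each $\phi$. We have
\[
Z^k-U^k=\sum_{j<k}Z^{k-1-j}(Y-Y_0)S^*U^j,\qquad \|(I-\zeta^\mu)S^*U^j\phi^\mu\|\prec(j+1)\mu^{-3/8}.
\]
It follows that $\|(Z^k-U^k)\phi^\mu\|\prec k^2M_1^{-3/8}$.

We now apply Lemma~\ref{block} to $q_1(t)$. The vectors $\phi_j(\bL/\mu)1$ have norm $O_\prec(\mu^{-1/2})$ and differ from $\phi_j^\mu1$ by $O_\prec(\mu^{-1})$. Therefore
\[
X_k^\mu(q_1)-X_k^{\mu/2}(q_1)=-\mu\ip{U^k\phi_1^\mu1}{\phi_2^\mu1}+O_\prec(k^2M_1^{-3/8})=O_\prec(k^2M_1^{-3/8}),
\]
where the last step is Proposition~\ref{cancel}. There are $O(\log N)$ scales $\mu=2^jM_0\le N^2$. For $\mu>N^2$, Lemma~\ref{block} gives the bound $O_\prec(k^2N/\mu)$, because $\|q_1\|\lesssim\|\bL1\|\prec N^{1/2}$. Thus,
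\begin{equation}\label{high}
|\hat q_1(k)-X_k^{M_0}(q_1)|\prec k^2M_1^{-3/8}.
\end{equation}

\emph{Step 5: Closing the estimate.} Equations \eqref{ref2}, \eqref{low}, and \eqref{high} give
\[
|\hat q_1(k)-\hat v(k)|\prec k^2N^{-\gamma}.
\]
The forcing of $q_1$ is therefore $\A q_1+e$, with $\|e\|_*\prec N^{-\gamma}$. Lemma~\ref{stab} now gives $|\hat q(k)-\hat q_1(k)|\prec k^3N^{-\gamma}$, which completes the proof.
\end{proof}

\subsection{Removal of the cutoff}

\begin{proof}[Proof of Theorem~\ref{thm}]
We split the $H^s$-norm at the wavenumber $\mu=N^{\gamma/8}$. Proposition~\ref{compare} and \eqref{vbds} show that, on $\mathcal G_N$,
\begin{equation}\label{rate}
\max_{N\le N'\le2N}\ \sup_{|t|\le T}\|\tilde u_{N'}(t)-v(t)\|_s\prec\mu^4N^{-\gamma}+\mu^{s+1/2}\lesssim N^{-\gamma_s}
\end{equation}
for some $\gamma_s>0$. In particular, the same bound holds for $\tilde u_{N'}-\tilde u_N$. By \eqref{summ} and the Borel--Cantelli lemma, the sequence $\tilde u_N$ is almost surely Cauchy. This proves (i).

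To prove (ii), let $\Psi^N_t\xi=v(t)+P_{>N}\xi$ for dyadic $N$. These maps form a group and preserve $\nu$. By \eqref{rate}, $\Psi_t^N\to\Phi_t$ almost surely, so $\Phi_t$ preserves $\nu$. Since $\Psi^N_{t'}$ preserves $\nu$, we have
\[
\Psi^N_t\Psi^N_{t'}\xi-\Phi_t\Psi^N_{t'}\xi\to0\qquad\text{in probability}.
\]
By Lusin's theorem, $\Phi_t$ is uniformly continuous on a compact set whose measure is arbitrarily close to one. Both $\Psi^N_{t'}\xi$ and $\Phi_{t'}\xi$ have law $\nu$, so $\Phi_t\Psi^N_{t'}\xi\to\Phi_t\Phi_{t'}\xi$ in probability. Passing to the limit in $\Psi^N_{t+t'}=\Psi^N_t\Psi^N_{t'}$ gives the group property.

For (iii), we have $\hat u_N(k,t)=e^{-2ikc_Nt}\hat{\tilde u}_N(k,t)$ and $c_N\to\infty$. By (i) and the Riemann--Lebesgue lemma, $u_N\to0$ as a distribution. A limit in $C([0,T];H^s)$ would therefore vanish, whereas $u_N(0)\to\xi\ne0$.

Finally, the estimates depend on $a$ only through $C_a$, so $\tilde u_N\to u$ in probability uniformly in $a$. For fixed $N$, an $L^2$-energy estimate shows that the smooth solution depends continuously on $a\in\ell^\infty$. These two facts prove (iv).
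\end{proof}

\begin{theorem}\label{thmilw}
For every depth $\delta>0$, conclusions (i)--(iii) of Theorem~\ref{thm} hold for the ILW equation \eqref{ilw}. In particular, the regularized ILW flow is global and preserves white noise. As $\delta\to\infty$, its solutions converge in probability in $C([-T,T];H^s(\T))$ to those of \eqref{main} with $a=0$.
\end{theorem}

\begin{proof}
If $u$ solves \eqref{ilw}, then $u(x+t/\delta,t)$ solves \eqref{main} with $a(k)=2k|k|/(e^{2\delta|k|}-1)$. Translations preserve $\nu$ and commute with the cut-off flows. The symbol $a$ satisfies \eqref{acond}, uniformly for $\delta\ge1$, and tends to zero as $\delta\to\infty$.
\end{proof}

\appendix
\section{Some estimates for the random Lax operator}

In this appendix, we prove the estimates for the initial data that were used above. They do not involve $\A$.

For a real, zero-mean trigonometric polynomial $u$ and $J=1,2,4,\dots$, let $u_J=(P_J-P_{J/2})u$, and define
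\begin{equation}\label{Theta}
\Theta(u)=1+\Bigl(\sum_JJ^{-1}\|u_J\|_{L^8}^2\Bigr)^{1/2}.
\end{equation}

\begin{lemma}\label{form}
For $f,h\in H^{1/2}\cap L^2_+$ and $\mu\ge1$,
\[
|\ip{uf}h|\lesssim\Theta(u)\left(\|f\|_{1/2}\|h\|_{1/8}+\|f\|_{1/8}\|h\|_{1/2}\right)
\lesssim\Theta(u)\mu^{-3/8}\|(D+\mu)^{1/2}f\|\,\|(D+\mu)^{1/2}h\|.
\]
In particular, $L_u\ge-C\Theta(u)^{8/3}$.
\end{lemma}

\begin{proof}
Since $f$ and $h$ have only nonnegative modes,
\[
\ip{u_Jf}h=\ip{u_JP_{>J/2}f}h+\ip{u_JP_{J/2}f}{P_{>J/2}h}.
\]
We use H\"older's inequality with exponents $8$, $2$, and $8/3$, and the embedding $H^{1/8}\subset L^{8/3}$. We then sum by the Cauchy--Schwarz inequality, using $\sum_JJ\|P_{>J/2}f\|^2\lesssim\|f\|_{1/2}^2$. The lower bound follows by taking $\mu=C\Theta(u)^{8/3}$.
\end{proof}

In the rest of the appendix,
\[
u=P_N\xi,\qquad L=L_u+c_N,\qquad N^{1/1000}\le\mu\le N^2,
\]
and $\phi\in C_c^\infty(0,\infty)$ is real. We have $\Theta(u)\prec1$, $\max_j|\hat u(j)|\prec1$, and $\|u_J\|_{L^\infty}\prec J^{1/2}$. The results also apply with $N'$ in place of $N$.

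\begin{lemma}\label{cutoff}
With $\phi_*(x)=\phi(x)/x$, we have
\[
\|\phi(L/\mu)-\phi(D/\mu)\|\prec\mu^{-3/8},\qquad \|\mu\phi(L/\mu)1+\phi_*(D/\mu)u\|\prec\mu^{1/8}.
\]
\end{lemma}

\begin{proof}
Let $R=\mu(L+\mu)^{-1}$ and $R_0=\mu(D+\mu)^{-1}$. By Lemma~\ref{form}, $R-R_0=R_0^{1/2}XR_0^{1/2}$ with $\|X\|\prec\mu^{-3/8}$. Since $\phi(L/\mu)$ is a smooth, compactly supported function of $R$, the first bound follows from \eqref{oplip}.

For the second, we have $\mu\phi(L/\mu)1=\phi_*(L/\mu)(c_N-\Pi u)$. We write $\phi_*(L/\mu)=h(R)R$ with $h\in C_c^\infty$. Then
\[
h(R)R-h(R_0)R_0=(h(R)-h(R_0))R+h(R_0)(R-R_0),
\]
and the result follows from $\|R_0^{1/2}\Pi u\|\prec\mu^{1/2}$.
\end{proof}

The next lemma is the place where the value of $c_N$ matters.

\begin{lemma}\label{resolvent}
Let $N\le N'\le2N$, $u'=P_{N'}\xi$, $L'=L_{u'}+c_{N'}$, and $M=N^{1/100}$. Then
\[
\|(L'+4M)^{-1}-(L+4M)^{-1}\|\prec N^{-3/16}.
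\]
\end{lemma}

\begin{proof}
Let $f=(L+4M)^{-1}h$ and $f'=(L'+4M)^{-1}h'$, where $\|h\|=\|h'\|=1$. By Lemma~\ref{form}, $\|f\|_{1/2}+\|f'\|_{1/2}\lesssim1$. With $w=u'-u$ and $\Delta=c_{N'}-c_N$, we have to estimate
\[
\ip{T_wf}{f'}-\Delta\ip f{f'}.
\]
Let $n_0=N^{1/2}$, $f_\flat=P_{n_0}f$, and $f_\sharp=f-f_\flat$, and similarly for $f'$. Then $\ip{T_wf_\flat}{f'_\flat}=0$, and Lemma~\ref{form} gives $\ip{T_wf_\sharp}{f'_\sharp}\prec N^{-3/16}$.

The function $p=T_wf_\flat$ has wavenumbers of order $N$, and $\|p\|\prec N^{1/2}$. With $R_0=(D+4M)^{-1}$, we have $f'=R_0(h'-c_{N'}f'+T_{u'}f')$. Using Lemma~\ref{form} for the term $T_{u'}f'_\sharp$, we get
\[
\ip{T_wf_\flat}{f'_\sharp}=\ip{R_0p}{T_{u'}f'_\flat}+O_\prec(N^{-3/16}).
\]
The first term on the right is
\[
\sum_{0\le j,l\le n_0}\hat f(j)\overline{\hat f'(l)}\,\sum_{m\ge0}\frac{\hat w(m-j)\overline{\hat u'(m-l)}}{m+4M}.
\]
The inner sum has mean $\delta_{jl}(\Delta+O(N^{-1/2}))$ and variance $O(N^{-1})$. Since $\sum_{j\le n_0}|\hat f(j)|\prec1$, and likewise for $f'$, it follows that
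\[
\ip{T_wf_\flat}{f'_\sharp}=\Delta\ip{f_\flat}{f'_\flat}+O_\prec(N^{-3/16}).
\]
The same calculation applies to $\ip{f_\sharp}{T_wf'_\flat}$, with $u$ in place of $u'$. In that case the mean is zero, because $u$ and $w$ are independent. Finally, $\ip{f_\sharp}{f'_\sharp}=O(N^{-1/2})$.
\end{proof}

Next, we approximately diagonalize $L$. Let $b$ be the zero-mean primitive of $u$, and let $V_s=e^{isT_b}$ and $V=V_1$. Summing over dyadic blocks gives
\begin{equation}\label{bmod}
\|b\|_{L^\infty}\prec1,\qquad \|b(\cdot+y)-b\|_{L^\infty}\prec\min\{|y|^{1/2},N^{1/2}|y|\}.
\end{equation}
We identify operators with their matrices in the basis $e^{inx}$. We define diagonal operators $\Gamma$, $\Lambda$ and weights $w$, $\theta$ by
\[
\Gamma_n=\sigma^2\sum_{n<j\le N}\frac1j,\qquad \Lambda_n=n+c_N-\Gamma_n,\qquad w_n=(1+n)^{-1/2},\qquad \theta_n=\min\{1,N^{1/2}w_n\}
\]
for $n\ge0$. The operator $\Lambda$ is deterministic, and $1\le\Lambda_{n+1}-\Lambda_n\le1+\sigma^2$.

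\begin{lemma}\label{conj}
We have $V^*LV=\Lambda-E$, where
\begin{equation}\label{class}
|E_{mn}|\prec w_m\theta_n+\theta_mw_n\qquad\text{uniformly in }m,n\ge0.
\end{equation}
\end{lemma}

\begin{proof}
We first show that conjugation by $V_s$, for $0\le s\le1$, preserves the bound \eqref{class}. Conjugating $V_s$ by a translation replaces $b$ by $b(\cdot+y)$, so
\[
\sum_m|e^{iy(m-n)}-1|^2|(V_s)_{mn}|^2\le\|b(\cdot+y)-b\|_{L^\infty}^2 .
\]
Taking $y=1/J$ and using \eqref{bmod}, we get
\[
\Bigl(\sum_{J\le|m-n|<2J}|(V_s)_{mn}|^2\Bigr)^{1/2}\prec J^{-1/2}\theta_J .
\]
In particular, $\sum_m|(V_s)_{mn}|\prec1$. We use this bound for $m\ge n/2$, and the Cauchy--Schwarz inequality with $J\sim n$ for $m<n/2$, to obtain
\[
\sum_mw_m|(V_s)_{mn}|\prec w_n,\qquad \sum_m\theta_m|(V_s)_{mn}|\prec\theta_n .
\]
These inequalities prove the claim.

Since $i[D,T_b]=T_u$, differentiation of $V_s^*(D-sT_u)V_s$ gives
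\[
V^*L_uV=D-\int_0^1sV_s^*CV_s\,ds,\qquad C=i[T_u,T_b].
\]
The functions $u$ and $b$ commute as multiplication operators on $L^2(\T)$, so only the omitted negative modes contribute to $C$, and
\[
C_{mn}=\sum_{j\ge1}\hat u(m+j)\overline{\hat u(n+j)}\left(\frac1{m+j}+\frac1{n+j}\right).
\]
This entry vanishes unless $m,n<N$. It has mean $2\Gamma_n\delta_{mn}$ and variance $O(w_m^2+w_n^2)$. Hence $C-2\Gamma$ satisfies \eqref{class}.

The entry $[\Gamma,T_b]_{mn}=(\Gamma_m-\Gamma_n)\hat b(m-n)$ vanishes unless $m,n<2N$, and it is $O_\prec(1/(1+\min\{m,n\}))$. Therefore
\[
V_s^*\Gamma V_s-\Gamma=\int_0^sV_r^*\,i[\Gamma,T_b]\,V_r\,dr
\]
also satisfies \eqref{class}. Since $\int_0^12s\,ds=1$, the result follows.
\end{proof}

We now regard all operators as acting on $L^2(\T)$. We extend $V$ by the identity and $e^{i\tau L}$ by zero, and we set $\Lambda_n=n$ for $n<0$.

\begin{lemma}\label{prop}
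With $g=e^{ib}$, we have, uniformly for $|\tau|\le2T$,
\[
\|(e^{i\tau L}-ge^{i\tau\Lambda}\bar g)\phi(D/\mu)\|\prec\mu^{-3/8}.
\]
\end{lemma}

\begin{proof}
Let $z$ be a normalized eigenvector of $\Lambda-E$ whose eigenvalue $\lambda$ is of order $\mu$. Choose $n$ to minimize $|\Lambda_n-\lambda|$. Then $n\sim\mu$, and $|\Lambda_m-\lambda|\ge|m-n|/2$ for every $m$. The sums $\alpha=\sum w_m|z_m|$ and $\beta=\sum\theta_m|z_m|$ are finite, since $z\in H^1$. By \eqref{class},
\[
|(\Lambda_m-\lambda)z_m|\prec w_m\beta+\theta_m\alpha .
\]
The sums over $m\ne n$ of $w_m^2$, $w_m\theta_m$, and $\theta_m^2$, each divided by $|m-n|$, are $O_\prec(w_n^2)$, $O_\prec(w_n)$, and $O_\prec(1)$, respectively. Hence
\[
\alpha\le w_n+O_\prec(w_n^2\beta+w_n\alpha),\qquad \beta\le1+O_\prec(w_n\beta+\alpha).
\]
Since $w_n\lesssim N^{-1/2000}$, it follows that $\beta\le2$ and $\alpha\le3w_n$. Therefore
\[
|z_m|\prec\frac{w_m+w_n}{|m-n|}\quad(m\ne n),\qquad |z_n|^2\ge\frac23,\qquad |\lambda-\Lambda_n|\prec w_n .
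\]
By Bessel's inequality, different eigenvectors have different indices $n$.

Consider the matrix whose columns, indexed by $n$, are the vectors $(e^{i\tau\lambda}-e^{i\tau\Lambda})z$. Its entries are $O_\prec((w_m+w_n)/(1+|m-n|))$. Its norm is $O_\prec(\mu^{-1/2})$, by Schur's test on the rows $m\sim\mu$ and the Hilbert--Schmidt bound on the other rows. Together with Lemmas~\ref{cutoff} and \ref{conj}, this gives
\[
\|(e^{i\tau L}-Ve^{i\tau\Lambda}V^*)\phi(D/\mu)\|\prec\mu^{-3/8}.
\]

It remains to replace $V$ by $g$. The convolution kernel of $\phi(D/\mu)$ and \eqref{bmod} show that the commutators of $\phi(D/\mu)$ with $b$ and with $e^{isb}$, $|s|\le1$, are $O_\prec(\mu^{-1/2})$. Moreover,
\[
(b-\Pi b\Pi)\phi(D/\mu)=(I-\Pi)[b,\phi(D/\mu)].
\]
Duhamel's formula then gives $\|(V^{\pm1}-g^{\pm1})\phi(D/\mu)\|\prec\mu^{-1/2}$. Since $\phi(D/\mu)$ commutes with $\Lambda$ and almost commutes with $g^{\pm1}$, the result follows.
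\end{proof}

Finally, we show that the high wavenumbers have a small net effect on each Fourier coefficient. The Cauchy--Schwarz inequality only bounds the following quantity by $O_\prec(1)$.

\begin{proposition}\label{cancel}
Let $U=e^{it(2L+1)}S^*$. Uniformly in $|t|\le T$ and $k\ge1$,
\[
\mu\ip{U^k\phi_1(L/\mu)1}{\phi_2(L/\mu)1}\prec k^2\mu^{-3/8}.
\]
\end{proposition}

\begin{proof}
We may assume that $k\le\mu$. Let $\zeta_j=\phi_{j*}(D/\mu)$. By Lemma~\ref{cutoff}, the left-hand side is
\[
\mu^{-1}\ip{U^k\zeta_1u}{\zeta_2u}+O_\prec(\mu^{-3/8}),
\]
and $\|\zeta_ju\|\prec\mu^{1/2}$.

Choose $r>0$ so that $\phi_1$ and $\phi_2$ are supported in $(2r,\infty)$, and let
\[
g_\flat=e^{iP_{r\mu}b},\qquad \mathcal U=g_\flat\,e^{it(2\Lambda+1)}e^{-ix}\,\overline{g_\flat}.
\]
We have $\|g-g_\flat\|_{L^\infty}\prec\mu^{-1/2}$. For each cutoff $\phi$, Lemma~\ref{prop} and the commutator bounds in its proof give
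\[
\|(U-\mathcal U)\phi(D/\mu)\|\prec\mu^{-3/8},\qquad \|[\mathcal U,\phi(D/\mu)]\|\prec\mu^{-1/2}.
\]
By telescoping, $\|(U^k-\mathcal U^k)\zeta_1\|\prec k^2\mu^{-3/8}$. It remains to estimate $\ip{\mathcal Qu}u$, where $\mathcal Q=\mu^{-1}\zeta_2\,\mathcal U^k\zeta_1$.

The operator $\mathcal Q$ depends only on $P_{r\mu}u$, and it involves only positive modes above $2r\mu$. Conditionally on $P_{r\mu}u$, the quantity $\ip{\mathcal Qu}u$ is therefore a Gaussian quadratic form. Its standard deviation is at most $\sigma^2\|\mathcal Q\|_{\mathrm{HS}}\lesssim\mu^{-1/2}$. Its mean is
\[
\sigma^2\mu^{-1}\sum_j\vartheta(j)\,(\mathcal U^k)_{jj},\qquad \vartheta(j)=(\phi_{1*}\phi_{2*})(j/\mu)\,\mathbf 1_{j\le N}.
\]
We have $\mathcal U^k=g_\flat\,m(D)e^{-ikx}\,\overline{g_\flat}$ for a multiplier with $|m|=1$. If $d_l$ are the Fourier coefficients of $\overline{g_\flat}$, then the last sum equals
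\[
\sum_ld_{l+k}\overline{d_l}\,\sum_nm(n)\vartheta(n-l).
\]
Since $|g_\flat|=1$ and $k\ne0$, we have $\sum_ld_{l+k}\overline{d_l}=0$. We may therefore subtract $\vartheta(n)$ from $\vartheta(n-l)$. The total variation of $\vartheta$ is $O(1)$, so the sum is bounded by
\[
C\sum_l|l|\,|d_l|\,|d_{l+k}|\le C\|\partial_xg_\flat\|=C\|P_{r\mu}u\|\prec\mu^{1/2}.
\]
Thus $\ip{\mathcal Qu}u\prec\mu^{-1/2}$. The bound is uniform in $t$, because $\|\partial_t\mathcal Q\|\prec N^C$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CFLOP} A. Chapouto, J. Forlano, G. Li, T. Oh, and D. Pilod, Intermediate long wave equation in negative Sobolev spaces, \emph{Proc. Amer. Math. Soc. Ser. B} 11 (2024).
\bibitem{CLO} A. Chapouto, G. Li, and T. Oh, Deep-water and shallow-water limits of statistical equilibria for the intermediate long wave equation, preprint, 2024.
\bibitem{NLS} \emph{Cubic NLS on the circle with white-noise initial data: a strong solution}, arXiv:2612.12903.
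\bibitem{De} Y. Deng, Invariance of the Gibbs measure for the Benjamin--Ono equation, \emph{J. Eur. Math. Soc.} 17 (2015), 1107--1198.
\bibitem{EKY} L. Erd\H{o}s, A. Knowles, and H.-T. Yau, Averaging fluctuations in resolvents of random band matrices, \emph{Ann. Henri Poincar\'e} 14 (2013).
\bibitem{GL} L. Gassot and T. Laurens, Global well-posedness for the ILW equation in $H^s(\T)$ for $s>-\frac12$, preprint, 2025.
\bibitem{Ge} P. G\'erard, An explicit formula for the Benjamin--Ono equation, \emph{Tunis. J. Math.} 5 (2023), 593--603; arXiv:2212.03139.
\bibitem{GK} P. G\'erard and T. Kappeler, On the integrability of the Benjamin--Ono equation on the torus, \emph{Comm. Pure Appl. Math.} 74 (2021), 1685--1747.
\bibitem{GKT} P. G\'erard, T. Kappeler, and P. Topalov, Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions, \emph{Acta Math.} 231 (2023).
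\bibitem{GT} P. G\'erard and P. Topalov, On the low regularity phase space of the Benjamin--Ono equation, arXiv:2308.07829.
\bibitem{HS} J. K. Hunter and J. Shu, Regularized and approximate equations for sharp fronts in the surface quasi-geostrophic equation and its generalizations, \emph{Nonlinearity} 31 (2018); arXiv:1709.03194.
\bibitem{KLV} R. Killip, T. Laurens, and M. Vi\c{s}an, Sharp well-posedness for the Benjamin--Ono equation, \emph{Invent. Math.} 236 (2024).
\bibitem{KMV} R. Killip, J. Murphy, and M. Vi\c{s}an, Invariance of white noise for KdV on the line, \emph{Invent. Math.} 222 (2020).
\bibitem{KS} C. Klein and J.-C. Saut, \emph{Nonlinear Dispersive Equations: Inverse Scattering and PDE Methods}, Springer, 2021.
\bibitem{LOZ} G. Li, T. Oh, and G. Zheng, On the deep-water and shallow-water limits of the intermediate long wave equation from a statistical viewpoint, preprint, 2022.
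\bibitem{Oh} T. Oh, Invariance of the white noise for KdV, \emph{Comm. Math. Phys.} 292 (2009), 217--236.
\bibitem{QV} J. Quastel and B. Valk\'o, KdV preserves white noise, \emph{Comm. Math. Phys.} 277 (2008).
\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics II}, Academic Press, 1975.
\bibitem{Tao} T. Tao, Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$, \emph{J. Hyperbolic Differ. Equ.} 1 (2004).
\bibitem{Tz} N. Tzvetkov, New non degenerate invariant measures for the Benjamin--Ono equation, \emph{C. R. Math.} 362 (2024), 77--86.
\bibitem{TV} N. Tzvetkov and N. Visciglia, Invariant measures and long time behaviour for the Benjamin--Ono equation, \emph{Int. Math. Res. Not.} (2014); arXiv:1207.1175.
\end{thebibliography}
\end{document}
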